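\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
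\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Real}{Real}

\begin{document}

\title[Non-polynomial character counts]{Non-polynomial character counts for general linear groups over finite local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Onn's conjecture that the number of irreducible characters of each degree of $\GL_n$, over a finite quotient of a discrete valuation ring, is a polynomial in the size of the residue field. The conjecture fails in every length $k\geq 2$, in particular for $\GL_n(\ZZ/p^2)$. In fact, the point count of any scheme of finite type over $\ZZ$ is a linear combination of such character counts. The same holds for the numbers of conjugacy classes with a given centralizer order. The proof singles out degrees that record incidences between points and lines in a plane.
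\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The irreducible characters of $\GL_n(\FF_q)$ were determined by Green \cite{Gre55}. His work shows that their degrees, and the number of characters of each degree, are given by polynomials in $q$. It is natural to ask what remains true over $\fo_k:=\fo/\pi^k$, where $\fo$ is a complete discrete valuation ring with uniformizer $\pi$ and residue field $\FF_q$ of characteristic $p$. For $k\geq 2$ and general $n$, the classification of characters contains wild matrix problems. Wildness alone does not rule out polynomial counts, as Kac's theorem on quiver representations shows \cite{Kac83}. Onn made a \textbf{polynomiality conjecture} for the automorphism groups of all finite $\fo$-modules. For free $\fo_k$-modules it reads:

\begin{conjecture}[{\cite[Conj.~1.3]{Onn08}}]\label{conj:Onn}
For each $n$ and $k$ there are finitely many polynomials $a_j,d_j\in\QQ[T]$ such that, for every $\fo$,
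\[
\sum_{\chi\in\Irr \GL_n(\fo_k)}\chi(1)^{-s}=\sum_j a_j(q)\,d_j(q)^{-s}.
\]
\end{conjecture}

The evidence comes from small ranks and special families. Onn \cite{Onn08} settled the case $n=2$. Avni--Klopsch--Onn--Voll \cite{AKOV16} treated $n=3$, with restrictions on $p$, and Singla \cite{Sin10} treated $k=2$, $n\leq 4$. The regular characters are known in all ranks \cite{KOS18,SS17}. A weaker conjecture of Onn says only that the left side depends on $\fo$ through $q$. It holds for $k=2$ \cite{Sin10}, and Hadas \cite{Had24} compared Witt vectors with power series for all $k$ and large $p$. In the opposite direction, Halasi--P\'alfy \cite{HP11} found non-polynomial class numbers for pattern groups. There the group can be tailored to a given variety, while $\GL_n(\fo_k)$ offers only the two parameters $n$ and $k$.

\subsection*{Main result}

In this article we show that Conjecture~\ref{conj:Onn} is false for every $k\geq2$. For a finite group $G$, let $\ch_d(G)$ be the number of irreducible complex characters of degree $d$. Let $\cl_d(G)$ be the number of conjugacy classes with centralizer of order $d$.

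Our first result says that character counts are as complicated as arbitrary point counts.

\begin{theorem}[Thm.~\ref{thm:configurations}, Section~\ref{subsec:universality}]\label{thm:main}
Fix $k\geq 2$ and a scheme $X$ of finite type over $\ZZ$. There are finitely many integers $n_j$, polynomials $D_j\in\ZZ[T]$ and rational functions $c_j\in\QQ(T)$ such that
\[
|X(\FF_q)|=\sum_j c_j(q)\,\ch_{D_j(q)}\bigl(\GL_{n_j}(\fo_k)\bigr)
\]
for every $\fo$ with $p$ sufficiently large. The $n_j$ can be taken larger than any given bound.
\end{theorem}

A function of a prime $p$ is called \textbf{PORC} if, for some modulus, it agrees with a polynomial on the large primes of each residue class.

\begin{corollary}\label{cor:main}
Fix $k\geq 2$. For infinitely many $n$ there is a polynomial $D\in\ZZ[T]$ such that
\[
p\longmapsto \ch_{D(p)}\bigl(\GL_n(\ZZ/p^k)\bigr)
\]
is not PORC. In particular, Conjecture~\ref{conj:Onn} fails for these $(n,k)$.
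\end{corollary}

Thus the conjecture cannot be repaired by excluding small primes or by imposing congruence conditions. Our second result is the analogue for conjugacy classes, where no condition on the characteristic is needed.

\begin{theorem}\label{thm:classes}
Theorem~\ref{thm:main} holds with $\cl$ in place of $\ch$, for every $\fo$ with $q$ sufficiently large. The first assertion of Corollary~\ref{cor:main} also holds for $\cl$.
\end{theorem}

The difficulty in both theorems is that a degree, or a centralizer order, is a single number, shared a priori by objects that one cannot classify. Our third result (Theorem~\ref{thm:isolation}) removes this difficulty. We regard matrices as $\fo_k[x]$-modules, and take direct sums of a few small modules with very large, generic multiplicities. The degree of an associated character then remembers the ranks of the summands and the lengths of all $\Hom$ spaces between them. Suitable $\Hom$ lengths define the incidence relation of a plane (Proposition~\ref{prop:plane}).

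Two ingredients are adapted from earlier work. The parametrization of characters in Section~\ref{subsec:units} is a finite version of Duflo's Mackey theory \cite{Duf82}, and the use of Sylow subgroups to compare cocycles follows Jaikin-Zapirain \cite{Jai06}. The passage from incidences to arbitrary schemes is von Staudt's construction, as used by Mn\"ev \cite{Mne88} and, for point counts, by Belkale--Brosnan \cite{BB03}. The combinatorial input on hook lengths is proved in Section~\ref{sec:hooks}.

We do not make the ranks $n$ explicit. We also do not decide whether the \emph{total} number of conjugacy classes of $\GL_n(\fo_k)$ is a polynomial in $q$.

\section{Preliminaries}

Throughout, $\len$ denotes length over $\fo$. For a statement $\mathsf P$, the symbol $[\mathsf P]$ is $1$ if $\mathsf P$ holds and $0$ otherwise. For a partition $\lambda$, let $\cH(\lambda)$ be the multiset of its hook lengths, and put $\bn(\lambda):=\sum_a(a-1)\lambda_a$. We write $(m^w)$ for the rectangle with $w$ rows of length $m$.

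\subsection{Matrices as modules}

By a \textbf{module} we mean an $\fo_k[x]$-module that is free of finite rank over $\fo_k$. Isomorphism classes of modules of rank $n$ are similarity classes in $\Mat_n(\fo_k)$. Set
\[
h(N,N'):=\len\Hom(N,N').
\]
If $f$ is monic, then $h(\fo_k[x]/(f),N)=\len\ker(f|_N)=\len N/fN$.

\begin{lemma}\label{lem:hom}
We have $h(N,N')=h(N',N)$. Moreover $h(N,N)\geq k\rk N$, with equality if and only if $N$ is cyclic.
\end{lemma}

\begin{proof}
Let $A,A'$ be the matrices of $x$. The maps $\phi\mapsto A'\phi-\phi A$ and $\phi'\mapsto\phi'A'-A\phi'$ are adjoint for the trace pairing, so their kernels have the same length.

Next, lift $A$ to $\tilde A\in\Mat_r(\fo)$. At least $r$ elementary divisors of $\operatorname{ad}\tilde A$ vanish, and each contributes $k$ to $h(N,N)$. Equality holds exactly when the other $r^2-r$ are units. This means that $A\bmod\pi$ has an $r$-dimensional centralizer, that is, $N/\pi N$ is cyclic. Now apply Nakayama's lemma.
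\end{proof}

By the Krull--Schmidt theorem, $N=\bigoplus_bN_b^{\sigma_b}$ with the $N_b$ indecomposable and pairwise non-isomorphic. If the local ring $\End N_b$ has residue field $\FF_{q^{d_b}}$, then
\begin{equation}\label{eq:KS}
\End N/\rad\End N\cong\prod_b\Mat_{\sigma_b}(\FF_{q^{d_b}}).
\end{equation}
The integer $d_b$ divides $\rk N_b$, because $N_b/\pi N_b$ is a module over $\End N_b$. We call $N_b$ \textbf{absolutely indecomposable} if $d_b=1$.

\subsection{Characters of unit groups}\label{subsec:units}

In this subsection $R$ is an $\fo$-subalgebra of $\Mat_n(\fo_k)$, and $p>nk$. Every nil subring $J$ of $R$ satisfies $J^{nk}=0$. So $\log:1+J\to J$ is a bijection, and the orbit method applies to $1+J$ \cite{Kaz77,BS08}. We use it in the following form, writing $J^\vee:=\Hom(J,\CC^\times)$. The irreducible characters $\pi_f$ of $1+J$ correspond to the orbits of $f\in J^\vee$, and $\pi_f\circ\exp$ is a multiple of the sum over the orbit. If $\fp\subset J$ is a Lie subring that is maximal isotropic for $f([\,\cdot\,,\cdot\,])$, then $\pi_f=\Ind_{\exp\fp}^{1+J}(f\circ\log)$.

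Put $\gamma(R):=|R^\times|/|R|$. For $F\in R^\vee$, define
\[
B_F(a,b):=F([a,b]),\qquad R_F:=\{a\in R: B_F(a,R)=1\}.
\]
The identity
\begin{equation}\label{eq:cyclic}
[ab,c]=[a,bc]+[b,ca]
\end{equation}
shows that $R_F$ is a subalgebra. Its unit group is the stabilizer of $F$ in $R^\times$.

Let $I\subset\rad R$ be an ideal, and let $\vartheta\in I^\vee$ be trivial on $[R,I]$. Then $\chi_\vartheta:=\vartheta\circ\log$ is an $R^\times$-invariant linear character of $1+I$. Set $\Omega:=\{F\in R^\vee:F|_I=\vartheta\}$.

\begin{proposition}\label{prop:families}
There are finitely many pairs $(S_\alpha,a_\alpha)$, with $S_\alpha$ a semisimple $\FF_q$-algebra and $a_\alpha\in\frac12\ZZ$, and bijections
\[
\Irr(R^\times\mid\chi_\vartheta)\cong\bigsqcup_\alpha\Irr S_\alpha^\times,\qquad
\Omega/R^\times\cong\bigsqcup_\alpha S_\alpha^\vee/S_\alpha^\times,
\]
with the following properties.
\begin{enumerate}
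\item If $\chi$ corresponds to $\psi\in\Irr S_\alpha^\times$, then $\chi(1)/\gamma(R)=q^{a_\alpha}\psi(1)/\gamma(S_\alpha)$.
\item If $F$ corresponds to $\xi\in S^\vee$, where $S=S_\alpha$, then
\[
R_F/\rad R_F\cong S_\xi/\rad S_\xi,\qquad |R/R_F|=q^{2a_\alpha}|S/S_\xi|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J=\rad R$. We use induction on $|R/I|$. We also use the following facts from Clifford theory \cite[Ch.~6, 8, 11]{Isa76}. A $G$-invariant irreducible character $\eta$ of a normal $p$-subgroup $K\subset G$ defines a class in $H^2(G/K,\CC^\times)$. This class determines the multiset of ratios $\chi(1)/\eta(1)$, for $\chi\in\Irr(G\mid\eta)$. It vanishes on Sylow subgroups for primes other than $p$, so it is determined by its restriction to a Sylow $p$-subgroup.

\medskip\noindent\textbf{Step 1. The case $I=J$.}
Put $S=R/J$ and take $F\in\Omega$. The form $B_F$ descends to $S$. By \eqref{eq:cyclic}, $a\mapsto B_F(a,\cdot)$ is a derivation from $S$ to the bimodule $S^\vee$. It is inner, since $S$ is separable over $\FF_p$. So $B_F=B_\xi$ for some $\xi\in S^\vee$, and $F_0:=F\xi^{-1}\in\Omega$ is trivial on $[R,R]$. Thus $\Omega=F_0S^\vee$ equivariantly, and $R_{F_0\xi}$ is the preimage of $S_\xi$ for every $\xi$.

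A Sylow $p$-subgroup of $R^\times$ has the form $1+J_1$ with $J_1$ a nil subring, and $F_0\circ\log$ extends $\chi_\vartheta$ to it. Hence $\chi_\vartheta$ extends to $R^\times$. Since $\gamma(R)=\gamma(S)$, the single pair $(S,0)$ has the required properties.

\medskip
From now on $I\neq J$. Both sets in the proposition decompose according to the $R^\times$-orbits of the characters $f\in J^\vee$ extending $\vartheta$. Fix such an $f$, and set
\[
R':=\{a\in R:f([a,J])=1\},\qquad I':=J\cap R',\qquad\vartheta':=f|_{I'}.
\]
By \eqref{eq:cyclic}, $R'$ is a subalgebra, and $R'^\times$ is the stabilizer of $f$. The triple $(R',I',\vartheta')$ satisfies our hypotheses, and $|R'/I'|<|R/I|$. Define $a\in\frac12\ZZ$ by
\[
q^{a}:=|R/R'|\cdot|J/I'|^{-1/2}.
\]
We show that the pairs for $(R',I',\vartheta')$, with exponents increased by $a$, account for the part lying over $f$.

\medskip\noindent\textbf{Step 2. Characters.}
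The character $\pi_f$ has degree $|J/I'|^{1/2}$ and inertia group $R'^\times(1+J)$. We claim that $\pi_f$ and $\chi_{\vartheta'}$ define the same cohomology class on
\[
R'^\times(1+J)/(1+J)=R'^\times/(1+I').
\]
Let $U=1+J_1$ be a Sylow $p$-subgroup of $R'^\times$. Choose ideals $0=J^{(0)}\subset\dots\subset J^{(m)}=J$ of the nilpotent ring $J_1+J$, with successive indices $p$. Following Vergne, let $\fp$ be the sum of the radicals of $f([\,\cdot\,,\cdot\,])$ on the $J^{(i)}$. It is a Lie subring by the Jacobi identity, and it is maximal isotropic by induction along the chain. It is $U$-stable and contains $I'$.

Put $P=\exp\fp$, so that $UP\cap(1+J)=P$. Extend $f\circ\log$ from $P$ to a one-dimensional projective representation of $UP$, with factor set inflated from $UP/P$. Its restriction to $U$ is a projective extension of $\chi_{\vartheta'}$. Its induction to $U(1+J)$ is a projective extension of $\pi_f$. Both have the same factor set, which proves the claim.

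The Clifford correspondence now matches the characters $\chi$ over $\pi_f$ with the characters $\chi'\in\Irr(R'^\times\mid\chi_{\vartheta'})$, in such a way that
\[
\chi(1)=[R^\times:R'^\times(1+J)]\,|J/I'|^{1/2}\chi'(1)=q^a\,\frac{\gamma(R)}{\gamma(R')}\,\chi'(1).
\]

\medskip\noindent\textbf{Step 3. Orbits.}
Let $F\in R^\vee$ extend $f$, and put $F':=F|_{R'}$. Taking orthogonals for $B_F$ gives
\[
J^\perp=R',\qquad R'^\perp=J+R_F,\qquad I'^\perp=J+R'.
\]
Every extension $F'$ of $\vartheta'$ arises in this way, and $F'$ determines $F$ up to $(R/(J+R'))^\vee$. For $y\in I'$ and $b\in R$,
\[
F\bigl((1+y)b(1+y)^{-1}\bigr)=F(b)\,B_F\bigl(y,b(1+y)^{-1}\bigr)=F(b)\,B_F(y,b).
\]
Since $I'^\perp=J+R'$, the group $1+I'$ is transitive on the fibers of $F\mapsto F'$. So this map is a bijection on $R'^\times$-orbits.

Finally, $R'_{F'}=R'\cap(J+R_F)=I'+R_F$ has the same semisimple quotient as $R_F$. From $|R/R'|=|J/(J\cap R_F)|$ we get
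\[
|R'/R'_{F'}|=\frac{|R'|\,|J\cap R_F|}{|R_F|\,|I'|}=q^{-2a}|R/R_F|.
\]
This completes the induction.
\end{proof}

\subsection{The degree formula}

Apply Proposition~\ref{prop:families} to $R=\Mat_n(\fo_k)$ and $I=0$, and call the indices $\alpha$ \textbf{families}. The trace form identifies $R^\vee/R^\times$ with the set of isomorphism classes of modules of rank $n$, and $R_F$ with the endomorphism ring. So each family consists of some characters and some modules. Let $N_\alpha$ be the module corresponding to the trivial element of $S_\alpha^\vee$. Then $S_\alpha$ is the algebra \eqref{eq:KS} for $N_\alpha=\bigoplus_bN_b^{\sigma_b}$, and $2a_\alpha=kn^2-h(N_\alpha,N_\alpha)$.

Recall Green's parametrization \cite[IV.6]{Mac95}. The irreducible characters of $\GL_\sigma(\FF_Q)$ are indexed by functions $\varphi\mapsto\lambda_\varphi$ from Frobenius orbits of multiplicative characters to partitions, with $\sum\deg\varphi\cdot|\lambda_\varphi|=\sigma$. There are $Q-1$ orbits of degree one. The degree of the character is
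\[
\prod_{j\leq\sigma}(Q^j-1)\prod_\varphi\frac{Q^{\deg\varphi\cdot\bn(\lambda_\varphi)}}{\prod_{u\in\cH(\lambda_\varphi)}(Q^{\deg\varphi\cdot u}-1)}.
\]
A character $\chi$ in the family $\alpha$ is given by one such function for each $b$. Its \textbf{components} are the pairs $c=(b,\varphi)$ carrying a nonempty partition $\lambda_c$. Set $d_c:=d_b\deg\varphi$ and $\rho_c:=\rk N_b/d_b$. These are positive integers, and
\begin{equation}\label{eq:rank}
\sum_cd_c|\lambda_c|\rho_c=n.
\end{equation}
Proposition~\ref{prop:families}(1) becomes:

\begin{corollary}\label{cor:degree}
For $p>nk$,
\[
\chi(1)=q^{\kappa}\,\frac{\prod_{j\leq n}(q^j-1)}{\prod_c\prod_{u\in\cH(\lambda_c)}(q^{d_cu}-1)},
\]
where
\[
2\kappa=kn^2-n(n+1)-h(N_\alpha,N_\alpha)+\sum_bd_b\sigma_b(\sigma_b+1)+2\sum_cd_c\bn(\lambda_c).
\]
\end{corollary}

For fixed $n$ and $k$, only finitely many functions of $q$ occur here. The polynomials $T$ and $T^u-1$, $u\geq1$, are multiplicatively independent. Hence, for large $q$, \emph{the number $\chi(1)$ determines $\kappa$ and the multiset $\bigsqcup_cd_c\cH(\lambda_c)$}.

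\begin{example}
Let $n=k=2$. There are $q^3$ modules whose reduction modulo $\pi$ is a Jordan block. They fall into $q^2$ families with $S_\alpha=\FF_q$ and $h(N_\alpha,N_\alpha)=4$, so that $\kappa=0$. We recover the $q^2(q-1)$ characters of $\GL_2(\fo_2)$ of degree $q^2-1$.
\end{example}

\section{Incidence geometry and universality}

\textbf{From now on}, $k\geq2$ is fixed.

\subsection{From character degrees to tuples of modules}

\begin{definition}\label{def:type}
A \textbf{type} $\tau$ consists of positive integers $r_1,\dots,r_t$ and a symmetric integer matrix $(h_{ij})$ with $0\leq h_{ij}\leq kr_ir_j$. A \textbf{tuple of type $\tau$} is a tuple $(N_1,\dots,N_t)$ of distinct isomorphism classes of absolutely indecomposable modules with
\[
\rk N_i=r_i,\qquad h(N_i,N_j)=h_{ij}.
\]
Let $\cN_\tau$ be the number of such tuples, and $\cN_\tau^\times$ the number of those on which $x$ acts invertibly. We call $\tau$ \textbf{separated} if:
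\begin{enumerate}
\item[(a)] $h_{ii}<e(kr_i-e+1)$ for every $i$ and every divisor $e>1$ of $r_i$;
\item[(b)] there is no pair $i\neq j$ such that $r_i=r_j$, $h_{ii}=h_{jj}=h_{ij}+1$, and $h_{il}=h_{jl}$ for all $l$ with $r_l\neq r_i$.
\end{enumerate}
\end{definition}

Fix the ranks $r_1,\dots,r_t$, and put $r:=\sum r_i$. Choose algebraically independent numbers $\theta_1,\dots,\theta_t\in(1,\frac32)$, and a number $0<\varepsilon<1$ smaller than all $|\theta_i-\theta_j|$, $i\neq j$. For a fixed positive integer $w$ and a large integer $M$, set
\[
m_i:=\lfloor\theta_iM\rfloor,\qquad n:=w\sum_ir_im_i<\tfrac32wrM.
\]
Below, \emph{bounded} means bounded independently of $M$. We use the following principle repeatedly:
\begin{itemize}
\item[$(*)$] For large $M$, an integer polynomial of degree at most $2$ with bounded coefficients that vanishes at $(m_1,\dots,m_t)$ is zero.
\end{itemize}
Indeed, there are finitely many such polynomials, and the top homogeneous part of a nonzero one does not vanish at $(\theta_1,\dots,\theta_t)$.

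\begin{proposition}\label{prop:hooks}
Let $(d_c,\lambda_c,\rho_c)$ be finitely many triples, with $d_c,\rho_c$ positive integers and $\lambda_c$ nonempty partitions. Suppose that \eqref{eq:rank} holds and that
\[
\bigsqcup_cd_c\cH(\lambda_c)=\bigsqcup_{i=1}^t\cH\bigl((m_i^w)\bigr).
\]
Suppose also that either $w>7r/\varepsilon$, or $w=1$ and every $\lambda_c$ has one row. If $M$ is large in terms of $w$, the $r_i$ and the $\theta_i$, then the triples are $(1,\lambda_i,r_i)$, $1\leq i\leq t$, where $\lambda_i$ is $(m_i^w)$ or its transpose.
\end{proposition}

We prove this in Section~\ref{sec:hooks}. Its purpose is the next theorem.

\begin{theorem}\label{thm:isolation}
Fix $r_1,\dots,r_t$, and let $\tau$ run over the types with these ranks.
\begin{enumerate}
\item There are arbitrarily large $n$, and distinct $D_\tau\in\ZZ[T^{\pm1}]$, such that for large $p$ and all separated $\tau$,
\[
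\ch_{D_\tau(q)}\bigl(\GL_n(\fo_k)\bigr)=(1-q^{-1})^t\,\cN_\tau.
\]
\item There are arbitrarily large $n$, and distinct $C_\tau\in\ZZ[T^{\pm1}]$, such that for large $q$ and all $\tau$,
\[
\cl_{C_\tau(q)}\bigl(\GL_n(\fo_k)\bigr)=\cN_\tau^\times.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), take an even $w>7r/\varepsilon$. For (2), take $w=1$. Then take $M$ large, and finally $p$ or $q$ large.

Call $\bigoplus_iN_i^{wm_i}$ a \textbf{$\tau$-module} if $(N_i)$ is a tuple of type $\tau$. The $m_i$ are distinct, so there are $\cN_\tau$ such modules. By \eqref{eq:KS} and $(*)$, a module $N$ of rank $n$ is a $\tau$-module if and only if
\begin{equation}\label{eq:taumodule}
\End N/\rad\End N\cong\prod_i\Mat_{wm_i}(\FF_q),\qquad h(N,N)=w^2\sum_{i,j}m_im_jh_{ij}.
\end{equation}
Here $(*)$ applies because the first condition bounds the ranks of the summands.

\medskip\noindent\textbf{Step 1. The characters of degree $D_\tau(q)$.}
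Define
\[
D_\tau:=T^{\kappa_\tau}\frac{\prod_{j\leq n}(T^j-1)}{\prod_i\prod_{u\in\cH((m_i^w))}(T^u-1)},
\]
where
\[
2\kappa_\tau:=kn^2-n(n+1)-w^2\sum_{i,j}m_im_j\bigl(h_{ij}-[i=j]\bigr)+\sum_iwm_i+2\sum_i\bn\bigl((m_i^w)\bigr).
\]
The exponent is an integer, as $w$ is even. The fraction is a polynomial, by the $q$-hook length formula and $\sum wm_i\leq n$. The $D_\tau$ are distinct by $(*)$.

Let $\chi$ have degree $D_\tau(q)$ and lie in the family $\alpha$. By Corollary~\ref{cor:degree} and Proposition~\ref{prop:hooks}, its components are the triples $(1,\lambda_i,r_i)$. Let the $i$-th component belong to the summand $N_{b(i)}$ of $N_\alpha$. This summand is absolutely indecomposable of rank $r_i$. Put $h'_{ij}:=h(N_{b(i)},N_{b(j)})$, and let $Y$ be the set of $i$ for which $\lambda_i$ is the transposed rectangle. The equality $\kappa=\kappa_\tau$ reads
\[
w^2\sum_{i,j}m_im_j\bigl(h'_{ij}-[b(i)=b(j)]-h_{ij}+[i=j]\bigr)=\sum_{i\in Y}wm_i(m_i-w).
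\]
By $(*)$ this is an identity of polynomials. Its linear terms give $Y=\emptyset$, and then
\begin{equation}\label{eq:decode}
h_{ij}-[i=j]=h'_{ij}-[b(i)=b(j)].
\end{equation}
If $b(i)=b(j)$ with $i\neq j$, then \eqref{eq:decode} shows that the pair $i,j$ violates (b). So $b$ is injective, and $N_\alpha$ is a $\tau$-module.

Conversely, suppose that $N_\alpha$ is a $\tau$-module. A character of degree $D_\tau(q)$ in the family $\alpha$ is obtained by placing $(m_i^w)$ on an orbit $\varphi$ of degree one, for each $i$. There are $(q-1)^t$ choices.

\medskip\noindent\textbf{Step 2. The $\tau$-modules in a family.}
Let $N$ be a $\tau$-module. It corresponds to some family $\alpha$ and some $\xi$, which we regard as an element of $S=S_\alpha$ by the trace form. Then $S_\xi$ is the centralizer of $\xi$, and its semisimple quotient is $\prod_i\Mat_{wm_i}(\FF_q)$. So all simple factors of $S$ are split over $\FF_q$, and all eigenvalues of $\xi$ lie in $\FF_q$. Moreover, there are distinct triples $(b(i),\beta_i,e_i)$ such that $\xi$ consists of $wm_i$ Jordan blocks of size $e_i$ and eigenvalue $\beta_i$ in the factor $b(i)$, for $1\leq i\leq t$.

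Define $h'_{ij}$ as before. Comparing ranks and using $(*)$, we get $r_i=e_i\rk N_{b(i)}$. Proposition~\ref{prop:families}(2) gives
\[
h(N,N)=h(N_\alpha,N_\alpha)-\dim S+\dim S_\xi.
\]
By $(*)$ again,
\[
h_{ij}=e_ie_j\bigl(h'_{ij}-[b(i)=b(j)]\bigr)+[b(i)=b(j),\ \beta_i=\beta_j]\min(e_i,e_j).
\]
Lemma~\ref{lem:hom} gives $h'_{ii}\geq kr_i/e_i$, so $h_{ii}\geq e_i(kr_i-e_i+1)$. By (a), every $e_i$ equals $1$. The last display then reduces to \eqref{eq:decode}, so $b$ is injective by (b). Thus $N_\alpha$ is a $\tau$-module and $\xi$ is central.

Conversely, if $N_\alpha$ is a $\tau$-module, then each of the $q^t$ central elements $\xi$ gives a $\tau$-module, by \eqref{eq:taumodule}. So there are $q^{-t}\cN_\tau$ such families. Together with Step~1, this proves (1).

\medskip\noindent\textbf{Step 3. Conjugacy classes.}
Now $w=1$. The automorphism group of $N=\bigoplus_bN_b^{\sigma_b}$ has order
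\[
q^{h(N,N)-\sum_bd_b\sigma_b(\sigma_b+1)/2}\prod_b\prod_{j\leq\sigma_b}(q^{d_bj}-1).
\]
Let $C_\tau(q)$ be this expression for the data in \eqref{eq:taumodule}. For large $q$, the order determines the exponent of $q$ and the multiset of the numbers $d_bj$. Apply Proposition~\ref{prop:hooks} to the triples $(d_b,(\sigma_b),\rk N_b/d_b)$. It shows that the order is $C_\tau(q)$ exactly when \eqref{eq:taumodule} holds. This proves (2).
\end{proof}

\subsection{A plane of modules}

We work in the plane whose \textbf{points} are the pairs $(s,z)\in\FF_q^2$ and whose \textbf{lines} are the graphs $z=us+v$. Vertical lines are not included.

\begin{definition}
A \textbf{configuration} $\cC$ consists of a finite nonempty set of points, a finite set of lines, and an incidence relation, such that no two points lie on the same set of lines. A \textbf{realization} sends its points to points of the plane, and its lines injectively to lines of the plane, preserving incidence and non-incidence. Let $\Real_\cC(q)$ be the number of realizations, and let $\nu$ be the total number of points and lines of $\cC$.
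\end{definition}

We first find this plane among the matrices over $\Lambda:=\FF_q[x]/(x^3)$, viewed as $\Lambda[y]$-modules. Write $h_\Lambda$ for the $\FF_q$-dimension of their $\Hom$ spaces, and denote a cyclic module by its characteristic polynomial. For $a\in\Lambda$, let $a_j$ be the coefficient of $x^j$. Consider
\begin{align}
f&=y^2+ay+b,&& a\in(x),\ b\in(x^2),\label{eq:f}\\
g&=y^3+uy^2+vy,&& u\in(x),\ v\in(x^2).\label{eq:g}
\end{align}
Attach to $f$ the point $(-a_1,\,b_2-a_1^2)$, and to $g$ the line $z=u_1s+v_2$. Each point and each line comes from exactly $q$ polynomials.

\begin{lemma}\label{lem:plane}
Let $f$ be as in \eqref{eq:f}, and let $g,g'$ be as in \eqref{eq:g}.
\begin{enumerate}
\item $h_\Lambda(f,g)=6$ if the point lies on the line, and $h_\Lambda(f,g)=5$ otherwise. If instead $v\in(x)\setminus(x^2)$, then $h_\Lambda(f,g)=4$.
\item $h_\Lambda(g,g')=7$ if and only if the two lines are distinct.
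\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v\in(x)$. As $ab=ub=0$, we have $g\equiv\delta y\pmod f$, where $\delta=a^2-b-ua+v$. As $\delta b=0$, the element $\delta y$ generates the ideal $\Lambda\delta y$ of $\Lambda[y]/(f)$. Hence $h_\Lambda(f,g)=6-\dim\Lambda\delta$. This equals $4$ if $v\notin(x^2)$. Otherwise $\delta=(a_1^2-b_2-u_1a_1+v_2)x^2$, which vanishes exactly in the case of incidence.

(2) Write $g'-g=\delta y^2+\delta'y$, with $\delta\in(x)$ and $\delta'\in(x^2)$. In the $9$-dimensional algebra $\Lambda[y]/(g)$, the ideal generated by this element is spanned by
\[
\delta y^2+\delta'y,\qquad x\delta y^2,\qquad(\delta'-\delta u)y^2.
\]
The last two are multiples of $x^2y^2$. So the span has dimension $2$ if $(\delta_1,\delta'_2)\neq(0,0)$, and dimension at most $1$ otherwise.
\end{proof}

Next we transport matrices over $\Lambda$ to $\fo_k$. Let $E\in\fo_k[x]$ be an \textbf{Eisenstein cubic}: it is monic, $E\equiv x^3\pmod\pi$, and $E(0)$ is a unit times $\pi$. For $B\in\Mat_e(\Lambda)$, lift the entries to polynomials of degree at most $2$, and set
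\[
N_B:=\fo_k[x]^e\big/(E-\pi^{k-1}B)\,\fo_k[x]^e.
\]
This is a module of rank $3e$, and $N_B/\pi N_B=\Lambda^e$.

\begin{lemma}\label{lem:transport}
\leavevmode
\begin{enumerate}
\item Let $B,B'$ have sizes $e,e'$. Reduction modulo $\pi$ maps $\Hom(N_B,N_{B'})$ onto $\Hom(B,B')$, and
\[
h(N_B,N_{B'})=3(k-1)ee'+h_\Lambda(B,B').
\]
In particular, $B\mapsto N_B$ preserves and reflects isomorphism and absolute indecomposability.
\item $N_B$ is killed by $\pi E$ and $x^3E$. If $B$ is nilpotent, then $\len N_B/xN_B=e$.
\item A module $N$ of rank $3e$ that is killed by $\pi E$ and $x^3E$, and has $\len N/xN=e$, is isomorphic to some $N_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A homomorphism is given by $e$ elements of $N_{B'}$ satisfying the relations of $N_B$. Let $\phi\in\Mat_{e'\times e}(\Lambda)$ be their reduction. The relations say $\pi^{k-1}(B'\phi-\phi B)=0$, that is, $B'\phi=\phi B$. Each $\phi$ has $q^{3(k-1)ee'}$ lifts. A homomorphism is invertible exactly when its reduction is, which gives the last assertion.

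(2) Clearly $\pi E$ acts as zero. Hence $x^3E$ acts as $E^2$, which is zero because $2k-2\geq k$. The quotient $N_B/xN_B$ is the cokernel of $E(0)-\pi^{k-1}B(0)$. For nilpotent $B$, this matrix is $\pi$ times an invertible one.

(3) As $N$ is free over $\fo_k$, we have $EN\subset\pi^{k-1}N$. So $N/\pi N$ is a $\Lambda$-module of dimension $3e$ with $e$ generators, and is therefore free. Lift a basis to $N$. Expressing $E$ times each lift in $\pi^{k-1}N\cong\Lambda^e$ defines a matrix $B$ and a surjection $N_B\to N$. The ranks agree, so it is an isomorphism.
\end{proof}

To force a module into these families by $\Hom$ lengths alone, we add four auxiliary modules. Given $\cC$, consider tuples consisting of
\begin{itemize}
\item modules $Z,W,U_1,U_2$ of ranks $1,3,6,6$;
\item a module $P$ of rank $6$ for each point, and a module $L$ of rank $9$ for each line.
\end{itemize}
Let $\cT_\cC$ be the set of types with these ranks that satisfy the following conditions, the remaining $\Hom$ lengths being arbitrary:
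\begin{align}
&h(Z,Z)=k,\quad h(W,W)=3k,\quad h(Z,W)=1;\label{eq:c1}\\
&h(U_j,U_j)=6k,\quad h(W,U_j)=3k,\quad h(U_1,U_2)=3k+3;\label{eq:c2}\\
&h(U_j,P)=6k,\quad h(U_j,L)=9k,\quad h(Z,P)=2,\quad h(Z,L)=3;\label{eq:c3}\\
&h(P,P)=12(k-1)+6,\quad h(W,P)\geq6(k-1)+2;\label{eq:c4}\\
&h(L,L)=27(k-1)+9,\quad h(W,L)=9(k-1)+3;\label{eq:c5}\\
&h(P,L)=18(k-1)+5+[\text{$P,L$ are incident in $\cC$}];\label{eq:c6}\\
&h(L,L')=27(k-1)+7\quad\text{for distinct lines of $\cC$}.\label{eq:c7}
\end{align}

\begin{proposition}\label{prop:plane}
Every $\tau\in\cT_\cC$ is separated, and
\[
\sum_{\tau\in\cT_\cC}\cN_\tau=(q-1)^2q^{10k-11+\nu}\Real_\cC(q),\qquad
\sum_{\tau\in\cT_\cC}\cN^\times_\tau=(1-q^{-1})\sum_{\tau\in\cT_\cC}\cN_\tau.
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1. The auxiliary modules.}
There are $q^k$ choices of $Z$. After translating $x$, we may assume $Z=\fo_k[x]/(x)$. On an indecomposable module, $x$ is either invertible or nilpotent. The nonzero $\Hom$ spaces in \eqref{eq:c1}--\eqref{eq:c3} show that $x$ is nilpotent on every member of the tuple. Before the translation, $x$ is therefore invertible on the tuple exactly when it is invertible on $Z$. This gives the second formula.

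The condition $\len W/xW=1$ says that $W=\fo_k[x]/(E)$ for an Eisenstein cubic $E$. There are $(q-1)q^{3k-4}$ choices.

By Lemma~\ref{lem:hom}, the first two conditions in \eqref{eq:c2} say that $U_j=\fo_k[x]/(EG_j)$, where $G_j$ is monic and $G_j\equiv x^3\pmod\pi$. Then
\[
h(U_1,U_2)=3k+\len\fo_k[x]/(G_1,G_2).
\]
So the third condition says that $(G_1,G_2)=(\pi,x^3)$. Equivalently, $G_2-G_1$ is $\pi$ times a polynomial with unit constant term. There are $q^{3k-3}\cdot(q-1)q^{3k-4}$ such pairs.

Altogether there are $(q-1)^2q^{10k-11}$ choices of $(Z,W,U_1,U_2)$.

\medskip\noindent\textbf{Step 2. Points and lines.}
The first two conditions in \eqref{eq:c3} say that each $P$ and $L$ is killed by the ideal $E\cdot(\pi,x^3)$. By Lemma~\ref{lem:transport}(3), each is some $N_B$, with $B$ of size $2$ or $3$ respectively. Note that $W$ is $N_B$ for the $1\times1$ zero matrix. We translate the remaining conditions by Lemma~\ref{lem:transport}(1), and apply Lemma~\ref{lem:hom} over $\Lambda$.

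Condition \eqref{eq:c4} says that the matrix of $P$ is cyclic, and that its characteristic polynomial has constant term in $(x^2)$. Condition \eqref{eq:c5} says that the matrix of $L$ is cyclic, with constant term zero. By indecomposability, these polynomials reduce to powers of $y$ modulo $x$. So $P$ is given by \eqref{eq:f}. Since $\cC$ has a point, \eqref{eq:c6} and Lemma~\ref{lem:plane}(1) show that $L$ is given by \eqref{eq:g}. By Lemma~\ref{lem:plane}, conditions \eqref{eq:c6} and \eqref{eq:c7} now say exactly that the attached points and lines realize $\cC$.

Conversely, take a realization and one of the $q^\nu$ choices of polynomials above it. By Lemma~\ref{lem:transport}, the resulting modules are absolutely indecomposable and satisfy all the conditions. They are also pairwise non-isomorphic. Indeed, two point modules are distinguished by a line, two line modules by \eqref{eq:c7}, and $U_1,U_2$ by \eqref{eq:c2}, while $h(U_j,U_j)\neq h(P,P)$. This proves the first formula.

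\medskip\noindent\textbf{Step 3. Separation.}
For $Z,W,U_1,U_2$ we have $h_{ii}=kr_i$, and (a) reads $(e-1)(kr_i-e)>0$. For $P$, the number $12k-6$ is smaller than $12k-2$, $18k-6$ and $36k-30$. For $L$, the number $27k-18$ is smaller than $27k-6$ and $81k-72$. So (a) holds.

For (b), we go through the pairs of equal rank. For $U_1,U_2$ we have $3k+3\neq6k-1$. For $U_j,P$ the diagonal entries differ. Two points have different $\Hom$ lengths with some line. For two lines, $h_{ij}=h_{ii}-2$.
\end{proof}

In conclusion, we obtain:

\begin{theorem}\label{thm:configurations}
Let $\cC$ be a configuration. There are arbitrarily large $n$, and a finite set $\mathcal D\subset\ZZ[T]$, such that for large $p$,
\[
\sum_{D\in\mathcal D}\ch_{D(q)}\bigl(\GL_n(\fo_k)\bigr)=(q-1)^{\nu+6}q^{10k-15}\Real_\cC(q).
\]
Likewise, there are arbitrarily large $n'$, and a finite set $\mathcal D'\subset\ZZ[T]$, such that for large $q$,
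\[
\sum_{D\in\mathcal D'}\cl_{D(q)}\bigl(\GL_{n'}(\fo_k)\bigr)=(q-1)^{3}q^{10k-12+\nu}\Real_\cC(q).
\]
\end{theorem}

\begin{proof}
Sum Theorem~\ref{thm:isolation} over $\cT_\cC$, with $t=\nu+4$, and apply Proposition~\ref{prop:plane}. If $D_\tau$ or $C_\tau$ involves a negative power of $T$, then its value at $q$ is not an integer. Such terms vanish and can be omitted.
\end{proof}

\subsection{Universality}\label{subsec:universality}

\begin{lemma}\label{lem:Staudt}
For every scheme $X$ of finite type over $\ZZ$, the function $q\mapsto|X(\FF_q)|$ lies in the $\QQ(q)$-span of the functions $\Real_\cC(q)$.
\end{lemma}

\begin{proof}
Consider finite systems of conditions on point variables and line variables. We allow incidence, equality, vertical alignment of two points, parallelism of two lines, and the negations of these.

\medskip\noindent\textbf{Step 1.} \emph{The number of solutions of any system lies in the span.}
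For points $P=(s,z)$, $P'=(s',z')$ and lines $L,L'$ of slopes $u,u'$, we have
\begin{align*}
[s=s']&=1-\#\{\text{lines through $P$ and $P'$}\}+q\,[P=P'],\\
[u=u']&=1-\#\{\text{points on $L$ and $L'$}\}+q\,[L=L'].
\end{align*}
So it suffices to treat systems involving only incidence, equality and their negations. We may assume that there is a point variable. For each point variable, add two distinct line variables passing through it. Each addition multiplies the count by $q(q-1)$. Now sort the solutions by their complete pattern of equalities and incidences, and identify equal variables. Each pattern that occurs is a configuration, since two distinct lines share at most one point. Its solutions are its realizations.

\medskip\noindent\textbf{Step 2.} \emph{Encoding $X$.}
By stratifying, we may assume that $X$ is affine. After introducing extra variables, it is defined by equations $a=bc+d$, in which each letter is a variable, $0$ or $1$.

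Begin with three points $O,O',O''$, where $O'$ is not vertically aligned with $O$, and $O''\neq O$ is. The group of maps $(s,z)\mapsto(\alpha s+\beta,\alpha'z+\beta's+\beta'')$, with $\alpha\alpha'\neq0$, has order $q^3(q-1)^2$. It preserves all our conditions and acts simply transitively on such triples. So we may normalize the three points to $(0,0),(1,0),(0,1)$.

The following constructions can be expressed by our conditions, and each has a unique outcome: the line through two points that are not vertically aligned; the parallel to a line through a point; the intersection of two non-parallel lines; the point of a line vertically aligned with a given point. They produce the axis $z=0$, the point $(1,1)$ and the diagonal $z=s$. Represent each variable $a$ by a point $(a,0)$ on the axis. From $(a,0)$ and $(b,0)$ we construct $(a,a)$, then the line $z=a$, and then $(b,a)$. The equation $a=bc+d$ says that $(c,a)$ lies on the line through $(0,d)$ parallel to the line through $O$ and $(1,b)$. The resulting system has $q^3(q-1)^2|X(\FF_q)|$ solutions.
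\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Corollary~\ref{cor:main} and Theorem~\ref{thm:classes}]
Lemma~\ref{lem:Staudt} and Theorem~\ref{thm:configurations} give Theorem~\ref{thm:main} and its analogue for $\cl$.

Now take $X=\operatorname{Spec}\ZZ[y]/(y^3-2)$ and $\fo=\ZZ_p$. Suppose that all the counts on the right side of Theorem~\ref{thm:main} are PORC, with a common modulus $m$ divisible by $3$. On the large primes $p\equiv1\pmod m$, the function $|X(\FF_p)|$ is then rational in $p$, with values in $\{0,3\}$. So it is constant there. But $\QQ(\sqrt[3]2)$ is not Galois over $\QQ$, so $y^3-2$ is irreducible over $\QQ(\zeta_m)$. By Chebotarev's theorem, both values occur infinitely often. Hence one of the counts is not PORC, and its rank $n_j$ can be taken arbitrarily large. The same argument applies to $\cl$.

Finally, Conjecture~\ref{conj:Onn} would give $\ch_{D(q)}(\GL_n(\fo_k))=\sum_{j:\,d_j=D}a_j(q)$ for all large $q$, which is a polynomial.
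\end{proof}

\section{The combinatorics of hook lengths}\label{sec:hooks}

In this section we prove Proposition~\ref{prop:hooks}. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $M\to\infty$, uniformly in the given triples. We use two standard descriptions of hook lengths. First,
\begin{equation}\label{eq:rect}
\cH\bigl((m^w)\bigr)=\{v+j:1\leq v\leq m,\ 0\leq j<w\}.
\end{equation}
Second, if $\beta_1>\beta_2>\cdots$ are the hook lengths in the first column of $\lambda$, then \cite[I.1, Ex.~1]{Mac95}
\begin{equation}\label{eq:beta}
\cH(\lambda)\sqcup\{\beta_a-\beta_b:a<b\}=\bigsqcup_a\{1,\dots,\beta_a\}.
\end{equation}

Call a triple \textbf{split} if $d_c=1$. Let $\mu(u)$ be the multiplicity of $u$ in $\bigsqcup_i\cH((m_i^w))$. Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is the contribution of the split triples. By \eqref{eq:rect},
\[
\mu(1)=t,\qquad \mu\leq tw,\qquad \mu(u)=0\ \text{ for }u\geq\tfrac32M+w,
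\]
and $\mu(u)=w\cdot\#\{i:m_i\geq u\}$ for all but $O(1)$ values of $u$.

\subsection{The split triples}

\begin{lemma}\label{lem:stacks}
There are integers $\ell_i=m_i+o(M)$ such that the partition of each split triple has the form $(\ell_{i_1}^w,\dots,\ell_{i_e}^w)$, up to transposition. Each index $i$ occurs exactly once among these partitions.
\end{lemma}

\begin{proof}
Hooks of length $1$ are removable corners. So the split partitions have $t$ removable corners in total, and each has at most $t$ distinct row lengths and at most $t$ distinct column lengths. Suppose that one of them has a Durfee square of side $s$. Among its first $s$ rows, at least $s/t$ have equal length, and likewise for columns. On the rectangle where these rows and columns meet, the hook length is constant along antidiagonals. Hence $s/t\leq tw$, so $s=O(1)$.

For $a\leq s$, the boxes of row $a$ outside the Durfee square have $\lambda_a-s$ distinct hook lengths, all in $[1,\lambda_a]$. The same holds for columns. Let $\mu^*(u)$ be the number of rows and columns of length at least $u$ in all split partitions. It follows that $\mu_1(u)=\mu^*(u)$ for all but $O(1)$ values of $u$.

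If $u$ is prime and $\mu_2(u)>0$, then some $d_c$ equals $u$. By \eqref{eq:rank}, these primes have sum at most $n$, so there are $O(\sqrt M)$ of them. Fix $\eta>0$. By the prime number theorem, for large $M$ every interval of length $\eta M$ in $[1,2M]$ contains a prime $u$ with
\[
\mu^*(u)=w\cdot\#\{i:m_i\geq u\}.
\]
Both sides are non-increasing in $u$. So, for each $i$, exactly $w$ of the rows and columns have length $m_i+o(M)$. Call these \emph{long}. All other rows and columns have length $o(M)$.

Each long row determines a removable corner, at the end of the last row of the same length in its partition. So does each long column. The corners coming from rows and from columns are different, because the Durfee squares are bounded. Different indices $i$ also give different corners. As there are only $t$ corners, the $w$ rows or columns belonging to $i$ are all rows or all columns, lie in one partition, and have a common length $\ell_i$. For the same reason, there are no other corners.

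Finally, a partition with both a long row and a long column would have a hook of length at least $2M-o(M)$, which is impossible. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:rectangles}
The split partitions are the $t$ rectangles $(\ell_i^w)$, up to transposition.
\end{lemma}

\begin{proof}
This is clear if all partitions have one row, so assume $w>7r/\varepsilon$. Transpose the split partitions into the form of Lemma~\ref{lem:stacks}, and call the $w$ rows of length $\ell_i$ a \emph{block}. All their first-column hook lengths exceed $M$.

Compare \eqref{eq:beta} for these partitions with \eqref{eq:beta} for the rectangles $(m_i^w)$. Pairs of rows within a block contribute the same differences in both cases. So, for $u\leq M$, the number $\mu_2(u)$ counts the pairs of rows in different blocks of one partition with $\beta_a-\beta_b=u$. All such differences lie in $(\varepsilon M,M)$.

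In particular, $\mu_2$ vanishes on $[1,\varepsilon M]$. Every non-split triple has $\mu_2(d_c)>0$, so $d_c>\varepsilon M$. By \eqref{eq:rank},
\[
\sum_u\mu_2(u)=\sum_{d_c>1}|\lambda_c|\leq\frac n{\varepsilon M}<\frac{3wr}{2\varepsilon}<w^2.
\]
A partition with two blocks would contribute at least $w^2$ to this sum.
\end{proof}

\subsection{The remaining triples}

\begin{proof}[Proof of Proposition~\ref{prop:hooks}]
By Lemma~\ref{lem:rectangles} and \eqref{eq:rect}, $\mu_2$ is a sum of $t$ functions. The $i$-th is supported within $o(M)$ of $m_i$ and has the sign of $c_i:=m_i-\ell_i$. These supports are disjoint and $\mu_2\geq0$, so $c_i\geq0$. Thus $\mu_2$ is the multiplicity function of
\[
\bigsqcup_i\{m_i-v+j:\ 0\leq v<c_i,\ 0\leq j<w\}\subset(M,2M).
\]
A non-split triple with $|\lambda_c|\geq2$ would contribute both $d_c$ and a number at least $2d_c$. So every non-split partition is a single box. These triples can therefore be indexed by $(i,v,j)$, with $d_c=m_i-v+j$. Write $\rho_{ivj}$ for their third entries, and $\rho_i$ for that of the $i$-th rectangle.

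From \eqref{eq:rank} and $n<\frac32wrM$ we get
\[
\rho_i<\tfrac32r,\qquad\sum_{i,v,j}\rho_{ivj}<\tfrac32wr.
\]
In particular, $c:=\sum_ic_i$ is bounded. Equation \eqref{eq:rank} now reads
\[
\sum_i\Bigl(w\rho_i+\sum_{v,j}\rho_{ivj}-wr_i\Bigr)m_i+\Delta=0,\qquad
\Delta:=-w\sum_i\rho_ic_i+\sum_{i,v,j}\rho_{ivj}(j-v).
\]
By $(*)$, the coefficients of the $m_i$ vanish, and $\Delta=0$.

Suppose that $c>0$. If $w=1$, then $j=0$ throughout, and $\Delta<0$. If $w>7r/\varepsilon$, then
\[
\Delta\geq-\tfrac32wrc+\tfrac12cw(w-1)-\tfrac32wrc=\tfrac12cw(w-1-6r)>0.
\]
Both are impossible. Hence $c=0$, there are no non-split triples, $\ell_i=m_i$, and $\rho_i=r_i$.
\end{proof}

\end{document}
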